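# Almost every base is approximation regular

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be a set of $l\ge 2$ real digits. For almost every $\lambda\in(1/l,1)$, we prove that the system $\{\lambda x+d\}_{d\in D}$ satisfies a Khintchine dichotomy for all approximating functions simultaneously, with no monotonicity assumption. Baker proved this on an interval of transversality and for a restricted class of functions. In particular, we prove his conjecture that almost every $\beta\in(1,2)$ is approximation regular.

## 1. Introduction

Fix $D\subset\mathbb R$ with $2\le l=\#D<\infty$. For $0<\lambda<1$, $a\in D^n$ and $\omega\in D^{\mathbb N}$, put
$$\phi_a(z)=\sum_{j=0}^{n-1}a_j\lambda^j+\lambda^nz,\qquad \pi_\lambda(\omega)=\sum_{j\ge0}\omega_j\lambda^j,\qquad X_\lambda=\pi_\lambda(D^{\mathbb N}).$$
Given $h:\mathbb N\to[0,\infty)$, consider the inequality
$$|x-\phi_a(z)|\le h(n)\,l^{-n},\qquad a\in D^n. \tag{1.1}$$
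If $\sum h(n)<\infty$, almost every $x$ has only finitely many solutions. The problem is to prove the converse for $x\in X_\lambda$.

### Previous results

Take first $D=\{0,1\}$ and $z=0$. Baker [1] calls $\beta=1/\lambda$ *approximation regular* if, for every $h$ with $\sum h(n)=\infty$, almost every $x\in X_\lambda$ has infinitely many solutions of $0\le x-\phi_a(0)\le h(n)2^{-n}$. He proved that Garsia numbers are approximation regular. He conjectured that almost every $\beta\in(1,2)$ is (see [2, Conjecture 1.1]).

Persson and Reeve [10] found the Hausdorff dimension for the rates $2^{-\alpha n}$, $\alpha>1$, for almost every $\lambda\in(1/2,1)$. Using estimates of Benjamini and Solomyak [5], Baker [2] proved full measure for each fixed $h\to\infty$ and almost every $\lambda\in(1/2,0.668)$.

The strongest result known to us is [3, Theorem 2.2]. Let $\mathscr H$ be the class of $h$ for which there is $\epsilon>0$ such that $\sum_{n\in B}h(n)=\infty$ for every $B\subset\mathbb N$ of upper density greater than $1-\epsilon$. This class contains $1/n$ but not $1/(n\log n)$. Let $\alpha_D$ be the infimum of the double zeros in $(0,1)$ of non-zero power series with coefficients in $D-D$. For two digits, $\alpha_D\approx0.668$.

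Baker proved that, for almost every $\lambda\in(1/l,\alpha_D)$, every $z\in X_\lambda$ and every $h\in\mathscr H$, a set of $x$ of positive measure has infinitely many solutions of (1.1). The set has full measure under a further regularity assumption on $h$. The later work [4] on shrinking targets and recurrence also uses the class $\mathscr H$ for typical parameters.

### New results

We remove both the restriction on $\lambda$ and the restriction on $h$.

**Theorem A.** *For almost every $\lambda\in(1/l,1)$, the set $X_\lambda$ has positive Lebesgue measure, and the following holds for every $h:\mathbb N\to[0,\infty)$ and every real sequence $y_n\to0$. Let $W$ be the set of $x$ such that, for infinitely many $n$,*
$$0\le x-y_n-\sum_{j=0}^{n-1}a_j\lambda^j\le h(n)\,l^{-n}\quad\text{for some }a\in D^n .$$
*If $\sum h(n)<\infty$, then $W$ is null. If $\sum h(n)=\infty$, then $W$ contains Lebesgue almost every point of $X_\lambda$.*

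The exceptional set of $\lambda$ does not depend on $h$ or $(y_n)$. Taking $y_n=\lambda^nz$ gives the full dichotomy for (1.1), for every $z$. Taking $D=\{0,1\}$ and $y_n=0$ proves Baker's conjecture.

**Corollary.** *Almost every $\beta\in(1,2)$ is approximation regular.*

For these families and the uniform measure, Theorem A also decides [3, Conjecture 10.1]. Its first assertion holds. Its second assertion, that a typical parameter admits a divergent $h$ with null limsup set, is false.

Theorem 2.2 of [3] also treats non-uniform measures, and we extend that part to the whole parameter range. Let $\mathfrak m$ be an ergodic shift-invariant probability measure on $D^{\mathbb N}$ with entropy $\mathfrak h>0$. Assume it is *slowly decaying*: for some $c_{\mathfrak m}\in(0,1)$, we have $\mathfrak m[ad]\ge c_{\mathfrak m}\mathfrak m[a]$ whenever $a$ is a non-empty word, $d\in D$ and $\mathfrak m[ad]>0$.

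Put $\delta_n=c_{\mathfrak m}^n$. Let $L_n$ be the set of words $a$ with $0<\mathfrak m[a]\le\delta_n$ whose proper prefixes all have measure greater than $\delta_n$. Then $\mathfrak m[a]\asymp\delta_n$ on $L_n$. Set $\mu_\lambda=\pi_\lambda\mathfrak m$ and
$$U_\lambda(z,h)=\limsup_{n\to\infty}\bigcup_{a\in L_n}B\big(\phi_a(z),\mathfrak m[a]h(n)\big).$$

**Theorem B.** *Fix $\omega\in D^{\mathbb N}$.*

1. *For almost every $\lambda\in(e^{-\mathfrak h},1)$, the measure $\mu_\lambda$ is absolutely continuous, and $\mu_\lambda(U_\lambda(\pi_\lambda\omega,h))=1$ for all $h\in\mathscr H$.*
2. *For each $h$ with $\sum h(n)=\infty$, we have $\mu_\lambda(U_\lambda(\pi_\lambda\omega,h))=1$ for almost every $\lambda\in(e^{-\mathfrak h},1)$.*

Thus parts 1 and 2 of [3, Theorem 2.2] hold with $\alpha_D$ replaced by $1$. So do parts 3 and 4, which are deduced from them in [3] without further use of transversality. For non-uniform $\mathfrak m$, we do not claim a single exceptional set for all divergent $h$.

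### Method and conventions

We view the points $\phi_a(z)$ as curves in the variable $t=\lambda$. Beyond $\alpha_D$ these curves can be tangent. In §§2–3 we discard a small part of the curves so that tangencies become rare. The one deep input is the restricted projection theorem of Gan, Guo and Wang [6].

In §4 we deduce equidistribution down to scale $l^{-n}$, on average in $\lambda$. This uses a local form of the classical $L^2$ projection argument, with a frequency decomposition as in Peres and Schlag [8].

Theorem A needs more: the exceptional sets of parameters must have measures summable in $n$. We obtain this in §§5–6 by decomposing the Riesz product formed by the last few digits. Section 7 completes the proofs.

We write $|S|$ for Lebesgue measure, $\|u\|_J=\sup_J|u|$, and $e(x)=e^{2\pi ix}$. Constants in $\lesssim$, and the exponent $c>0$, may change from line to line. They never depend on $n$, $t$ or the scales. We use Remez's inequality: if $q$ is a real polynomial of degree at most $N$, $J$ is an interval and $S\subset J$ has positive measure, then
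$$\|q\|_J\le(4|J|/|S|)^N\sup_S|q|.$$

## 2. A projection lemma

Identify $x\in\mathbb R^N$ with the polynomial $q_x(t)=\sum_{j=0}^{N-1}x_jt^j/j!$. Fix $k\le N$. For $t\in[-1,1]$, let $P_t$ be the orthogonal projection onto the span of the vectors representing the functionals $x\mapsto q_x^{(i)}(t)$, $0\le i<k$. Thus $|P_tx|\asymp\max_{i<k}|q_x^{(i)}(t)|$. A *$\rho$-slab at $t$* is the preimage under $P_t$ of a cube in a fixed grid of side $\rho$.

**Theorem GGW** ([6, Theorem 2.1], for the moment curve). *Let $N\ge2$, $0<\alpha<k$ and $\epsilon>0$. Let $\sigma$ be a finite measure on the unit ball with $\sigma(B(x,r))\le Br^\alpha$ for all $x$ and $r$. Let $\mathbb W$ be a family of $\rho$-slabs at parameters in $\rho\mathbb Z\cap[-1,1]$. If each point of $\operatorname{supp}\sigma$ lies in at least $\rho^{\epsilon-1}$ of them, then*
$$\#\mathbb W\gtrsim_{N,\alpha,\epsilon}\sigma(\mathbb R^N)\,B^{-1}\rho^{-1-\alpha+C(N)\sqrt\epsilon}.$$

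Let $(f_a)_{a\in A}$ be a finite family of smooth functions on a compact interval $J$ with $|J|\le1$, and let $p$ be a finite measure on $A$. A *selection* is a Borel family of subsets $G_t\subset A$, $t\in J$. Its *loss* is $\int_Jp(A\setminus G_t)\,dt$. Write $\Pi^1_ta=f_a(t)$ and $\Pi^2_ta=(f_a(t),f_a'(t))$.

**Lemma 1.** *Let $k\in\{1,2\}$, $0<\alpha\le k$, $K\ge1$, $\eta>0$ and $0<\rho\le1$. Suppose that $\|f_a^{(j)}\|_J\le C_j$ for all $a$ and $j$. Suppose also that*
$$p\{a:\|f_a-f\|_{J'}\le r\}\le B\,(|J|/|J'|)^Kr^\alpha$$
*for all intervals $J'\subset J$, all functions $f$ and all $r\ge\rho$. Then there is a selection with loss $\lesssim\rho^c|J|\,p(A)$ such that*
$$p\{a\in G_t:\Pi_t^ka\in Q\}\le B\rho^{\alpha-\eta}$$
*for every $t$ and every axis-parallel cube $Q$ of side $\rho$. The constants depend only on $\alpha,K,\eta$ and $(C_j)$.*

*Proof.* We may assume that $\eta<\alpha$. We may also assume that $\rho$ is small, since otherwise the empty selection works. Let $G_t$ consist of those $a$ for which
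$$p\{b:|\Pi^k_tb-\Pi^k_ta|_\infty\le\rho\}\le B\rho^{\alpha-\eta}.$$
Only the loss needs to be estimated.

Divide $J$ into equal intervals $J'$ with $|J'|/|J|\asymp\rho^{\eta/(4K)}$. Fix one and parametrise it affinely by $[-1,1]$; this only decreases derivatives. Put $N=\lceil8K/\eta\rceil$. The Taylor polynomial of $f_a$ of degree less than $N$ now approximates $f_a$ in $C^1$ to within $O(\rho^2)$. Dividing these polynomials by a fixed constant gives points $x_a\in B(0,1/2)\subset\mathbb R^N$ with
$$p\{a:|x_a-x|\le r\}\lesssim B\rho^{-\eta/4}r^\alpha\qquad(r\ge\rho).$$

Call a slab at a parameter in $\rho\mathbb Z\cap[-1,1]$ *heavy* if the $x_b$ in its $C\rho$-neighbourhood have total mass greater than $B\rho^{\alpha-\eta}$, where $C$ is a large constant. There are $\lesssim p(A)B^{-1}\rho^{-1-\alpha+\eta}$ heavy slabs. If $a\notin G_t$, and $t'$ is a grid parameter with $|t-t'|\le\rho$, then every slab at $t'$ meeting $B(x_a,\rho)$ is heavy.

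Choose $\epsilon$ with $C(N)\sqrt\epsilon=\eta/4$. Let $A'$ be the set of $a$ with $|\{t\in[-1,1]:a\notin G_t\}|>2\rho^\epsilon$. For each $a\in A'$, spread the mass $p(a)$ uniformly over $B(x_a,\rho)$. The resulting measure $\sigma$ satisfies $\sigma(B(x,r))\lesssim B\rho^{-\eta/4}r^{\alpha-\eta/4}$ for all $r>0$. Each point of its support lies in at least $\rho^{\epsilon-1}$ heavy slabs. Theorem GGW, with exponent $\alpha-\eta/4$, gives
$$p(A')B^{-1}\rho^{-1-\alpha+3\eta/4}\lesssim p(A)B^{-1}\rho^{-1-\alpha+\eta}.$$
So the loss on $J'$ is $\lesssim(\rho^{\eta/4}+\rho^\epsilon)|J'|\,p(A)$. Sum over $J'$. ∎

## 3. Tangencies are rare

Fix a compact interval $I\subset(0,1)$ and $K\ge1$. For functions on $I$ put
$$d(f,g)=\inf_{J\subset I}|J|^{-K}\|f-g\|_J,$$
where $J$ ranges over intervals. Fix $1<s\le s'$ such that
$$4\kappa:=\min(s,2)-1-(s'-s)>0. \tag{3.1}$$
A finite family $(f_a)_{a\in A}$ with a measure $p$ is *$\delta$-admissible* if $p(A)\le1$, each $p(a)\le\delta$, and the following hold with fixed constants.

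* **(A1)** $\|f_a^{(j)}\|_I\le C_j$ for all $a$ and $j$.
* **(A2)** $p\{b\ne a:d(f_a,f_b)\le r\}\lesssim r^s$ for all $a$ and all $r>0$.
* **(A3)** For $0<r\le1$, the set $A$ can be partitioned into $\lesssim r^{-s'}$ cells, on each of which $\|f_a-f_b\|_I\le r$ and $\|f'_a-f'_b\|_I\le r$.

By (A2), for every function $f$ and every interval $J\subset I$,
$$p\{b:\|f_b-f\|_J\le r\}\lesssim(r|J|^{-K})^s+\delta. \tag{3.2}$$

### 3.1. Our families are admissible

Let $I=[\lambda_0,\lambda_1]$ and let $E\subset\mathbb R$ be finite. For all sufficiently large $K$, every power series $u$ with coefficients in $E$ and a zero of exact order $j$ at the origin satisfies
$$d(u,0)\gtrsim\lambda_0^{\,j}. \tag{3.3}$$

Indeed, the series $v=u/t^j$ lie in a compact family of non-zero holomorphic functions on the unit disc. By compactness, there is an integer $K$ with $\max_{i\le K}|v^{(i)}(t)|\gtrsim1$, uniformly in $v$ and $t\in I$. On an interval $J$, the Taylor polynomial of degree $K$ at an endpoint then has supremum $\gtrsim|J|^K$, while the remainder is $O(|J|^{K+1})$. So $\|v\|_J\gtrsim|J|^K$ for short $J$, and hence for all $J$. Increasing $K$ preserves this bound.

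**Lemma 2.** *Each point of $(e^{-\mathfrak h},1)$ has a neighbourhood $I=[\lambda_0,\lambda_1]\subset(e^{-\mathfrak h},1)$ with the following property. For every $\epsilon>0$, there is $\Sigma'\subset D^{\mathbb N}$ with $\mathfrak m(\Sigma')>1-\epsilon$ such that the family*
$$A=\{a\in L_n:\mathfrak m([a]\cap\Sigma')>0\},\qquad p(a)=\mathfrak m([a]\cap\Sigma'),\qquad f_a(t)=\pi_t(a\omega)$$
*is $\delta_n$-admissible, uniformly in $n$. Any sufficiently large $K$ may be used, and $\lambda_0^s\ge e^{-\mathfrak h}$.*

*Proof.* Take $\zeta>0$, and put $\lambda_2=\lambda_1+\zeta$ and
$$s=\frac{\mathfrak h-\zeta}{\log(1/\lambda_0)},\qquad s'=\frac{\mathfrak h+\zeta}{\log(1/\lambda_2)}.$$
If $I$ is short and $\zeta$ is small, then $\lambda_2<1$ and (3.1) holds. By the Shannon–McMillan–Breiman and Egorov theorems, we can choose $\Sigma'$ so that every cylinder $[v]$ of length $j$ meeting $\Sigma'$ satisfies
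$$e^{-j(\mathfrak h+\zeta)}\lesssim\mathfrak m[v]\lesssim e^{-j(\mathfrak h-\zeta)}.$$

Condition (A1) is clear. For (A2), note that no word of $L_n$ is a prefix of another. By (3.3), the words $b$ counted in (A2) all share with $a$ a prefix of some length $j$ with $\lambda_0^j\lesssim r$. Their total mass is $\lesssim\lambda_0^{js}\lesssim r^s$.

For (A3), group the words by their first $j$ letters, leaving shorter words as singletons. There are $\lesssim\lambda_2^{-js'}$ groups, each of $C^1$-diameter $O(\lambda_2^j)$. ∎

In the *uniform case*, when $\mathfrak m$ is the uniform Bernoulli measure, we take $c_{\mathfrak m}=1/l$, $L_n=D^n$ and $\Sigma'=D^{\mathbb N}$. We also drop the tail $\omega$, which cancels in all differences, and use $f_a(t)=\sum_{j<n}a_jt^j$.

### 3.2. The tangency estimate

Fix an integer $M\ge\max(8,Ks)$ with $M(s-1)\ge(K+1)s+1$. In this subsection the family is $\delta$-admissible, and
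$$\delta\le H\le1,\qquad\theta=H^{1/(M+s)}.$$
The choice of $M$ gives
$$(H\theta^{-K-1})^s\le H\theta. \tag{3.4}$$
In the next two proofs we may assume that $\theta$ is small, since otherwise the empty selection works.

**Lemma 3.** *There is a selection $G^0$ with loss $\lesssim\theta^c$ such that, for every $t$ and every rectangle $R=[x,x+\theta^M]\times[y,y+\theta]$,*
$$p\{a\in G^0_t:\Pi^2_ta\in R\}\lesssim\theta^{M+\kappa}.$$

*Proof.* Put $s_0=\min(s,2)$. By (3.2), Lemma 1 applies with $k=2$, $\alpha=s_0$, $\rho=\theta$, $\eta=\kappa$, $B\asymp1$, and $Ks$ in place of $K$. It gives a selection $G^1$ under which each square of side $\theta$ receives mass $\lesssim\theta^{s_0-\kappa}$.

Take the partition in (A3) with $r=\theta$. At time $t$, discard each cell $P$ with $p(P\cap G_t^1)<\theta^{s'+\kappa}$. This costs $\lesssim\theta^c+\theta^\kappa$. The cells whose images meet $R$ are mapped into $O(1)$ squares of side $\theta$. So at most $O(\theta^{s_0-s'-2\kappa})$ remaining cells have images meeting $R$.

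For a cell $P$ and $r\ge\theta^M$, (3.2) and $\delta\le\theta^{M+s}$ give
$$p\{a\in P:\|f_a-f\|_J\le r\}\lesssim\min(\theta,r|J|^{-K})^s+\delta\lesssim\theta^{s-1}|J|^{-K}r.$$
Apply Lemma 1 to each cell, with $k=\alpha=1$, $\rho=\theta^M$ and $\eta=\kappa/M$. At total cost $\lesssim\theta^c$, each cell now contributes mass $\lesssim\theta^{s-1+M-\kappa}$ to $R$. By (3.1), the product of the two bounds is $\theta^{M+\kappa}$. ∎

The selection in the next result works for every comparison curve $f$ at once. This will matter in §6.

**Proposition 4.** *There is a selection $G$ with loss $\lesssim\theta^c$ such that, for every smooth $f$ obeying the bounds in (A1),*
$$\int_Ip\Big\{b\in G_t:\ d(f_b,f)>H\theta^{-K-1},\ |f_b(t)-f(t)|\le H,\ |f_b'(t)-f'(t)|\le\theta\Big\}dt\lesssim\theta^cH .$$

*Proof.* Divide $I$ into intervals $J$ with $\theta/2\le|J|\le\theta$. In each, choose $t_J$ at which $p(A\setminus G^0_t)$ is at most its average over $J$. Partition $G^0_{t_J}$ into the slope classes
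$$A_{J,i}=\{b\in G^0_{t_J}:i\theta\le f_b'(t_J)<(i+1)\theta\},\qquad i\in\mathbb Z.$$
Put $\rho=H\theta^{-\kappa}$ and $N=\lceil M+s\rceil$.

*Step 1: non-concentration in a class.* We claim that if $J'\subset J$, $|J'|=\ell|J|$ and $r\ge\rho$, then for every function $g$,
$$p\{b\in A_{J,i}:\|f_b-g\|_{J'}\le r\}\lesssim\theta^\kappa\ell^{-M}r. \tag{3.5}$$
If $r\le\theta^M$, then (3.2) bounds the left side by a constant times
$$r\,\ell^{-Ks}\theta^{M(s-1)-Ks}+\delta.$$
This suffices, because $\delta\le\theta^\kappa\rho$.

Suppose $r>\theta^M$, and let $b,b'$ both be counted in (3.5). On $J$, the function $f_b-f_{b'}$ is within $O(\theta^M)$ of a polynomial of degree less than $M$. Remez's inequality gives $\|f_b-f_{b'}\|_J\lesssim\ell^{-M}r$. So the points $\Pi^2_{t_J}b$ lie in $O(\ell^{-M}r\theta^{-M})$ of the rectangles in Lemma 3. This proves (3.5).

*Step 2: the selection.* Apply Lemma 1 to each class on $J$, with $k=\alpha=1$, $B\asymp\theta^\kappa$, $\eta=\kappa/(2N^2)$, and $M$ in place of $K$. Let $S_b\subset J$ be the set of times at which $b$ is discarded. Then $\sum_bp(b)|S_b|\lesssim\theta^c|J|$. Moreover, for all $t\in J$ and $x\in\mathbb R$,
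$$p\{b\in A_{J,i}:t\notin S_b,\ |f_b(t)-x|\le\rho\}\lesssim\theta^\kappa\rho^{1-\eta}\le H\theta^{-\kappa/(2N)}. \tag{3.6}$$

Let $S_b^*$ be the union of the open intervals $J'\subset J$ with $|J'\cap S_b|>|J'|/2$. The maximal inequality gives $|S_b^*|\lesssim|S_b|$. For $t\in J$ put
$$G_t=\{b\in G^0_{t_J}:t\notin S_b^*\}.$$
This selection has loss $\lesssim\theta^c$.

*Step 3: from height $\rho$ to height $H$.* Fix $f$ and $J$. Let $b\in G^0_{t_J}$ satisfy $d(f_b,f)>H\theta^{-K-1}$, and put $u=f_b-f$. Then $\|u\|_J>2^{-K}H/\theta\ge\rho$. The Taylor polynomial $q$ of $u$ of degree $N$ satisfies $\|u-q\|_J\le H\le\rho/10$.

Let $J'$ be a component of $\{t\in\operatorname{int}J:|q(t)|<\rho/2\}$. Since $\|q\|_J>\rho/2$, we have $\|q\|_{J'}=\rho/2$. By Remez's inequality,
$$|\{t\in J':|q(t)|\le2H\}|\lesssim\theta^{\kappa/N}|J'|.$$
We have $|u|\le\rho$ on $J'$. If $J'\not\subset S_b^*$, then $|J'|\le2|J'\setminus S_b|$. Summing over the components gives
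$$|\{t\in J\setminus S_b^*:|u(t)|\le H\}|\lesssim\theta^{\kappa/N}\,|\{t\in J\setminus S_b:|u(t)|\le\rho\}|.$$

Only $O(1)$ classes contain a $b$ with $|f_b'-f'|\le\theta$ somewhere on $J$. Sum the last inequality over these classes with weights $p(b)$, and use (3.6) with $x=f(t)$. The contribution of $J$ is $\lesssim\theta^{\kappa/(2N)}H|J|$. Now sum over $J$. ∎

## 4. Equidistribution on average

Fix a smooth even probability density $\varphi$ supported in $[-1,1]$. Put
$$\varphi_\rho(x)=\rho^{-1}\varphi(x/\rho),\qquad\psi_\rho=\varphi_\rho-\varphi_{2\rho},\qquad\Psi=\psi_1*\psi_1.$$
Fix a smooth $\chi\ge0$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Then
$$\int\chi(\tau)|\Psi(x+\tau y)|\,d\tau\lesssim\frac1{1+|y|},\qquad\Big|\int\chi(\tau)\Psi(x+\tau y)\,d\tau\Big|\lesssim\frac1{(1+|y|)^3}, \tag{4.1}$$
and both integrals vanish unless $|x|\le4+2|y|$. For the second bound, substitute $v=x+\tau y$, expand $\chi((v-x)/y)$ to first order in $v$, and use $\int\Psi=\int v\Psi(v)\,dv=0$.

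For an admissible family, let $\nu_t$ be the image of $p$ under $a\mapsto f_a(t)$. Given a selection $G$ and $0<L\le|I|$, let $\nu_{t,\tau}$ be the image of $p|_{G_t}$ under
$$a\mapsto f_a(t)+L\tau f_a'(t).$$
Let $\Omega=\{(t,\tau)\in I\times[-1,1]:t+L\tau\in I\}$. Translating $\psi_\rho$ by $v$ changes it by $O(|v|/\rho)$ in $L^1$, and all supports are bounded. Hence, for $(t,\tau)\in\Omega$ and $\rho\le1$,
$$\|\psi_\rho*\nu_{t+L\tau}\|_1\lesssim\|\psi_\rho*\nu_{t,\tau}\|_2+p(A\setminus G_t)+L^2/\rho. \tag{4.2}$$
Also, every measurable $Z\ge0$ on $I$ satisfies
$$\int_IZ\le\iint_\Omega Z(t+L\tau)\,dt\,d\tau. \tag{4.3}$$

**Proposition 5.** *For a $\delta$-admissible family and $\delta\le\rho\le1$,*
$$\int_I\|\psi_\rho*\nu_t\|_1\,dt\lesssim\sqrt{\delta/\rho}+\rho^c.$$

*Proof.* We may assume that $\rho$ is small. Take $G$ from Proposition 4 with $H=\rho$, and put $L=\rho/\theta$. Then $L^2/\rho\le\theta$.

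Write $u=f_a-f_b$. Let $\mathcal E(t)$ be the $p\times p$ mass of the pairs $(a,b)\in G_t^2$ with $|u(t)|\le\rho$ and $|u'(t)|\le\theta$. The diagonal has mass at most $\delta$. By (A2) and (3.4), the other pairs with $d(f_a,f_b)\le H\theta^{-K-1}$ have mass $\lesssim\rho\theta$. Proposition 4 with $f=f_a$ handles the rest. So
$$\int_I\mathcal E\lesssim\delta+\theta^c\rho.$$

Fix $t$. For $i\in\mathbb Z^2$, let $p_i$ be the mass of those $a\in G_t$ for which $\Pi^2_ta$ lies in the $i$-th rectangle of a $\rho\times\theta$ grid. By (4.1) and its support condition,
$$\begin{aligned}\int\chi(\tau)\|\psi_\rho*\nu_{t,\tau}\|_2^2\,d\tau&=\frac1\rho\sum_{a,b\in G_t}p(a)p(b)\int\chi(\tau)\Psi\Big(\frac{u(t)}\rho+\tau\frac{u'(t)}\theta\Big)d\tau\\&\lesssim\frac1\rho\sum_{i,i'}\frac{p_ip_{i'}}{(1+|i-i'|)^3}\lesssim\frac1\rho\sum_ip_i^2\le\frac{\mathcal E(t)}\rho.\end{aligned}$$
Now apply (4.2), (4.3) and the Cauchy–Schwarz inequality. ∎

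## 5. Decomposing a Riesz product

Put
$$g(y)=\frac1l\Big|\sum_{d\in D}e(dy)\Big|^2,\qquad g^{\otimes m}(y_1,\dots,y_m)=\prod_jg(y_j).$$
We write trigonometric polynomials on $\mathbb R^m$ as $F(y)=\sum_w\hat F(w)e(w\cdot y)$, and put $\|\hat F\|_1=\sum_w|\hat F(w)|$.

The product $g^{\otimes m}$ has mean $1$, and its coefficients sum to $l^m$. The next lemma lowers this sum by an exponential factor, at the price of an error with exponentially small mean. The proof is an explicit form of the two-constants argument from complex interpolation.

**Lemma 6.** *There are $c_0>0$ and a finite set $E$ with $D-D\subset E\subset\mathbb R$, both depending only on $D$, with the following property. For every $m\ge1$, there are real trigonometric polynomials $F_1,F_2$ with frequencies in $E^m$ such that*
$$g^{\otimes m}\le F_1+F_2,\qquad F_2\ge0,$$
$$\|\hat F_1\|_1\le l^me^{-c_0m},\qquad\hat F_1(0)\le2,\qquad\max_w|\hat F_2(w)|\le e^{-c_0m}.$$

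*Proof.* The additive group generated by $D$ is isomorphic to some $\mathbb Z^k$. Trigonometric polynomials with frequencies in this group are pull-backs of trigonometric polynomials on $\mathbb T^k$. We work on $\mathbb T^k$ with Haar measure. There $\int g=1$, and $g>0$ almost everywhere, since $g$ is a non-zero, non-negative trigonometric polynomial.

For $z\in\mathbb C$ put $g_z=g+z(g-1)$, and let $b=(l-1)/l$. Then
$$\|\hat g_z\|_1=1+(l-1)|1+z|=l\big(1+b\operatorname{Re}z+O(|z|^2)\big).$$
Next, $0\le|g_z|-\operatorname{Re}g_z\le2|z||g-1|$. At each point where $g>0$, this difference is $O(|z|^2)$ as $z\to0$. Since $\int g_z=1$, dominated convergence gives
$$\int|g_z|=1+o(|z|).$$
We can therefore fix $r>0$ such that, on the circle $|z|=r$,
$$\|\hat g_z\|_1\le l\,e^{b\operatorname{Re}z+br/8},\qquad\int|g_z|\le e^{br/16}.$$

The functions $|g_z|$, $|z|=r$, are equicontinuous. Take their Fejér means of a fixed high order and add a small constant. This gives trigonometric polynomials $q_z\ge|g_z|$, continuous in $z$, with $\int q_z\le e^{br/8}$. Their frequencies lie in one finite set $E$, which we enlarge to contain $D-D$.

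Put $\Theta(z)=-\frac b2z+\frac b{4r}z^2$. Write $z=re^{i\vartheta}$ and $x=|\cos\vartheta|$. On the right half of the circle,
$$\operatorname{Re}\Theta(z)=\tfrac{br}4(2x^2-2x-1)\le-\tfrac{br}4.$$
On the left half,
$$\operatorname{Re}\Theta(z)+b\operatorname{Re}z=\tfrac{br}4(2x^2-2x-1)\le-\tfrac{br}4.$$
Since $\Theta(0)=0$, the mean value property gives
$$g^{\otimes m}=\frac1{2\pi}\int_0^{2\pi}e^{m\Theta(z)}g_z^{\otimes m}\,d\vartheta.$$

Let $F_1$ be the contribution of the left half. It is real by conjugation symmetry, and $\|\hat F_1\|_1\le l^me^{-mbr/8}$. The contribution of the right half is bounded in absolute value by
$$F_2=\frac{e^{-mbr/4}}{2\pi}\int_{-\pi/2}^{\pi/2}q_z^{\otimes m}\,d\vartheta.$$
As $F_2\ge0$, we have $|\hat F_2(w)|\le\hat F_2(0)\le e^{-mbr/8}$. Finally, $\hat F_1(0)\le1+\hat F_2(0)\le2$. Take $c_0=br/8$. ∎

## 6. The critical scale

We now work in the uniform case. Let $\nu_t^n$ be the distribution of $\sum_{j<n}a_jt^j$ for uniformly chosen $a\in D^n$. The next result upgrades the average bound of Proposition 5 to a bound that holds for all but very few $t$.

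**Proposition 7.** *Let $I$ be as in Lemma 2. There are $C,c>0$ such that, for all $n$ and all $\rho$ with $\delta:=l^{-n}\le\rho\le1$,*
$$\int_I\Big(\|\psi_\rho*\nu^n_t\|_1-C\sqrt{\delta/\rho}\Big)_+dt\lesssim\rho^c.$$

*Proof.* We may assume that $n$ is large.

*Choice of constants.* We choose the constants in the following order.

1. Take $E$ and $c_0$ from Lemma 6. Take $K$ such that (3.3) holds for this $E$.
2. Let $M$ be as in §3.2, and let $c_1\le1$ be an exponent for which Proposition 4 holds. We take the bounds $C_j$ large enough to cover all power series with coefficients in $D\cup E$.
3. Put $H=\delta^{1-\beta}$ and $\theta=H^{1/(M+s)}$, where $\beta\in(0,1/8)$ is fixed so small that $\theta^{c_1}H\le\delta^{1+\beta}$.
4. Fix $\gamma\in(0,\beta)$ with $(\#E)^\gamma\le l^{\beta/2}$, and put $m=\lfloor\gamma n\rfloor$. Then $(\#E)^m\le\delta^{-\beta/2}$.
5. Fix $\eta>0$ with $\eta<\beta/2$ and $\eta\log l<c_0\gamma$.

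If $\rho\ge\delta^{1-\beta/2}$, then $\delta/\rho\le\rho^{\beta/2}$, and Proposition 5 gives the result. So assume $\delta\le\rho\le\delta^{1-\beta/2}$. Put $L=H/(4\theta)$. Since $M\ge8$ and $\beta<1/8$, we have $L^2/\rho\le\delta^{1/2}$.

*Step 1: a selection on the first $n-m$ digits.* Let $A=D^{n-m}$, with $p(a)=l^m\delta\le H$ and $f_a(t)=\sum_{j<n-m}a_jt^j$. This family is $l^m\delta$-admissible, with constants independent of $\gamma$.

Identify $w\in E^m$ with the polynomial $w(t)=\sum_{j=n-m}^{n-1}w_jt^j$. For a triple $(a,b,w)\in A\times A\times E^m$ put
$$u=f_a+w-f_b.$$
Call the triple *trivial* if $a=b$ and $w=0$. Otherwise $u$ is a non-zero polynomial of degree less than $n$ with coefficients in $E$. By (3.3) and Lemma 2,
$$d(f_b,f_a+w)\gtrsim\lambda_0^n\ge\delta^{1/s}.$$
By (3.4), $H\theta^{-K-1}\le\delta^{(1+\beta)/s}$. So every non-trivial triple satisfies the distance condition of Proposition 4 with $f=f_a+w$.

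Take the selection $G$ of Proposition 4, and fix $(a,w)$. Consider the times $t$ at which some $b\in G_t$ gives a non-trivial triple with $|u(t)|\le H$ and $|u'(t)|\le\theta$. Each $b$ has mass at least $\delta$, so these times have measure $\lesssim\theta^{c_1}H/\delta\le\delta^\beta$. Discard $a$ at these times. Doing this for all $(a,w)$ costs $\lesssim(\#E)^m\delta^\beta\le\delta^{\beta/2}$.

Also intersect with the selection of Lemma 1 at scale $H$, with $k=\alpha=1$, $B\asymp1$ and our $\eta$. Its hypothesis holds by (3.2). We obtain a selection, still called $G$, with loss $\lesssim\delta^c$ and two properties valid for every $t$.

* **(i)** No non-trivial triple with $a,b\in G_t$ has both $|u(t)|\le H$ and $|u'(t)|\le\theta$.
* **(ii)** $p\{b\in G_t:|f_b(t)-x|\le r\}\lesssim r\delta^{-\eta}$ for all $x$ and all $r\ge H/4$.

On words of length $n$ we use the selection $G_t\times D^m$. The last $m$ digits thus remain independent and uniform. Let $\nu_{t,\tau}$ be the corresponding linearised measure from §4.

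*Step 2: a positive functional.* Fix $t$, and let $x(\tau)=(t^j+L\tau jt^{j-1})_{n-m\le j<n}\in\mathbb R^m$. For a trigonometric polynomial $F$ on $\mathbb R^m$, put
$$\Lambda_\tau(F)=l^{-m}\int_{\mathbb R}|\hat\psi_\rho(\xi)|^2\,\Big|\sum_{a\in G_t}p(a)\,e\big(\xi(f_a(t)+L\tau f_a'(t))\big)\Big|^2F(\xi x(\tau))\,d\xi .$$
This is a positive linear functional. By Plancherel's theorem,
$$\|\psi_\rho*\nu_{t,\tau}\|_2^2=\Lambda_\tau(g^{\otimes m}). \tag{6.1}$$

Suppose $F$ has frequencies in $E^m$. Expanding the square and using $\int|\hat\psi_\rho(\xi)|^2e(\xi v)\,d\xi=\rho^{-1}\Psi(v/\rho)$, we get
$$\Lambda_\tau(F)=\Delta\,\hat F(0)+\sum_{w\in E^m}\hat F(w)R_w(\tau). \tag{6.2}$$
Here $\Delta=\Psi(0)\,p(G_t)\,\delta/\rho\ge0$ comes from the trivial triples, and
$$R_w(\tau)=\frac{l^{-m}}\rho\sum_{\substack{a,b\in G_t\\(a,b,w)\text{ non-trivial}}}p(a)p(b)\,\Psi\Big(\frac{u(t)+L\tau u'(t)}\rho\Big).$$

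*Step 3: two bounds for $R_w$.* We claim that
$$\int\chi|R_w|\,d\tau\lesssim n\,l^{-m}\delta^{-\eta},\qquad\Big|\int\chi R_w\,d\tau\Big|\lesssim\delta^{\beta-\eta}. \tag{6.3}$$

A triple contributes only if $|u(t)|\le4\rho+2L|u'(t)|$. If also $|u'(t)|\le\theta$, then $|u(t)|\le H$, which (i) excludes. So $v<|u'(t)|\le2v$ for one of $O(n)$ values $v=2^i\theta$, $i\ge0$. Since $Lv\ge H/4\ge\rho$, we then have $|u(t)|\lesssim Lv$. By (ii), for fixed $w$ and $v$, the contributing pairs $(a,b)$ have mass $\lesssim Lv\delta^{-\eta}$.

By (4.1), these pairs contribute $\lesssim l^{-m}\delta^{-\eta}$ to the first integral in (6.3). They contribute $\lesssim l^{-m}\delta^{-\eta}(\rho/(Lv))^2$ to the second. Summing over $v$ and using $(\rho/H)^2\le\delta^\beta$ proves (6.3).

*Step 4: conclusion.* By Lemma 6, (6.1), (6.2) and positivity,
$$\|\psi_\rho*\nu_{t,\tau}\|_2^2\le2\Delta+Y(t,\tau),\qquad Y(t,\tau)=\sum_w|\hat F_1(w)||R_w(\tau)|+\Lambda_\tau(F_2)\ge0.$$
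Apply the first bound in (6.3) to $F_1$. Apply (6.2) and the second bound to $F_2$. Since $\Delta\lesssim1$, we obtain
$$\int\chi(\tau)Y(t,\tau)\,d\tau\lesssim ne^{-c_0m}\delta^{-\eta}+e^{-c_0m}+(\#E)^m\delta^{\beta-\eta}\lesssim\delta^c,$$
uniformly in $t$. By (4.2), for a suitable $C$ and all $(t,\tau)\in\Omega$,
$$\Big(\|\psi_\rho*\nu^n_{t+L\tau}\|_1-C\sqrt{\delta/\rho}\Big)_+\lesssim Y(t,\tau)^{1/2}+p(A\setminus G_t)+\delta^{1/2}.$$
Integrate over $\Omega$ and use (4.3). The result is $\lesssim\delta^c\le\rho^c$. ∎

## 7. Proofs of the theorems

### 7.1. From equidistribution to approximation

The next lemma is a variant of the second moment argument in [3, Proposition 3.4].

**Lemma 8.** *Let $\mu$ be an absolutely continuous probability measure on $\mathbb R$. Let $\nu^n$ be probability measures with finite supports $S_n$, and let $h:\mathbb N\to[0,\infty)$. Suppose that for every $\epsilon>0$ there is $Q\ge1$ such that*
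$$\sum_{n\in\mathcal N}h(n)=\infty,\qquad\text{where }\ \mathcal N=\{n:\|\varphi_{Q\delta_n}*\nu^n-\mu\|_1\le\epsilon\}.$$
*Then $\mu$-almost every $x$ lies in $S_n+[0,h(n)\delta_n]$ for infinitely many $n$.*

*Proof.* Replacing $h$ by $\min(h,1/2)$ preserves the hypothesis, so assume $h\le1/2$. If the conclusion fails, there is a compact set $Z$, with $\mu(Z)=2\epsilon>0$, that misses $S_n+[0,h(n)\delta_n]$ for all large $n$. Take $Q$ and $\mathcal N$ for this $\epsilon$. Constants below may depend on $\mu$, $Z$ and $Q$.

For $n\in\mathcal N$, the closed $Q\delta_n$-neighbourhood of $S_n$ has $\mu$-measure at least $1-\epsilon$. By absolute continuity, it covers a part of $Z$ of Lebesgue measure $\gtrsim1$. Let $T_n$ be a maximal $\delta_n$-separated subset of $\{y\in S_n:\operatorname{dist}(y,Z)\le Q\delta_n\}$. Then $\#T_n\asymp\delta_n^{-1}$.

Put $B_n=T_n+[0,h(n)\delta_n]$, so that $|B_n|\asymp h(n)$. If $n<n'$ are in $\mathcal N$, each interval of $B_n$ meets $\lesssim1+h(n)\delta_n/\delta_{n'}$ intervals of $B_{n'}$. Hence
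$$|B_n\cap B_{n'}|\lesssim h(n)h(n')+h(n')\,\delta_{n'}/\delta_n.$$
Since $\delta_n$ is geometric and $\sum_{\mathcal N}h=\infty$, the Cauchy–Schwarz inequality gives
$$\Big|\bigcup_{n\in\mathcal N,\ n\ge n_1}B_n\Big|\gtrsim1,$$
uniformly in $n_1$. For large $n_1$, however, this union lies in $\{x:0<\operatorname{dist}(x,Z)\le(Q+1)\delta_{n_1}\}$. The measure of this set tends to $0$ as $n_1\to\infty$, a contradiction. ∎

### 7.2. Summing over scales

It suffices to work on one interval $I=[\lambda_0,\lambda_1]$ from Lemma 2, since countably many such intervals cover $(e^{-\mathfrak h},1)$.

Fix $\epsilon$ and $\Sigma'$ as in that lemma. Let $\tilde\nu^n_t$ be the image of $p$ under $a\mapsto f_a(t)$ at level $n$, and let $\tilde\mu_t=\pi_t(\mathfrak m|_{\Sigma'})$. Every word of positive measure has $\mathfrak m[a]\gtrsim c_{\mathfrak m}^{|a|}$. So words in $L_n$ have length at least $n-O(1)$, and $c_{\mathfrak m}\le e^{-\mathfrak h}<\lambda_1$. In particular,
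$$\|\varphi_\rho*(\tilde\nu^n_t-\tilde\mu_t)\|_1\lesssim\lambda_1^n/\rho. \tag{7.1}$$

Letting $n\to\infty$ in Proposition 5 gives $\int_I\|\psi_\rho*\tilde\mu_t\|_1\,dt\lesssim\rho^c$. Sum this over the scales $\rho/2,\rho/4,\dots$. It follows that $\varphi_{2^{-j}\rho}*\tilde\mu_t$ converges in $L^1$ for almost every $t$. So $\tilde\mu_t$ is absolutely continuous for almost every $t$, and
$$\int_I\|\varphi_\rho*\tilde\mu_t-\tilde\mu_t\|_1\,dt\lesssim\rho^c. \tag{7.2}$$
As $\epsilon$ is arbitrary, $\mu_t$ is absolutely continuous for almost every $t\in I$.

Choose integers $j_n\to\infty$ with $\rho_n=2^{j_n}\delta_n\asymp\lambda_1^{n/2}$. By (7.1), (7.2) and telescoping, for integers $0\le q\le j_n$,
$$\|\varphi_{2^q\delta_n}*\tilde\nu^n_t-\tilde\mu_t\|_1\le\sum_{q\le j<j_n}\|\psi_{2^j\delta_n}*\tilde\nu^n_t\|_1+r_n(t), \tag{7.3}$$
where $r_n\ge0$ and $\sum_n\int_Ir_n<\infty$.

### 7.3. Proof of Theorem A

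The convergence case is the Borel–Cantelli lemma.

In the uniform case, $\tilde\nu^n_t=\nu^n_t$ and $\tilde\mu_t=\mu_t$. By Proposition 7, the sum in (7.3) is at most $C'2^{-q/2}$ plus a non-negative function of $t$ whose integral is $O(\rho_n^c)$. These integrals are summable in $n$. Therefore, for almost every $t\in I$ and every integer $q\ge0$,
$$\limsup_{n\to\infty}\|\varphi_{2^ql^{-n}}*\nu^n_t-\mu_t\|_1\le C'2^{-q/2}. \tag{7.4}$$

Fix such a $t=\lambda$ for which $\mu_\lambda$ is absolutely continuous. Let $y_n\to0$ and $\sum h(n)=\infty$. Translation is continuous on $L^1$, so (7.4) still holds when $\nu^n_\lambda$ is translated by $y_n$. Hence, for each $\epsilon$, the set $\mathcal N$ in Lemma 8 contains all large $n$ once $Q=2^q$ is large enough. Lemma 8 gives $\mu_\lambda(W)=1$.

Finally, an absolutely continuous self-similar measure with positive weights is equivalent to Lebesgue measure restricted to the attractor ([7], [9]; see [3, Lemma 3.10]). So $|X_\lambda|>0$ and $|X_\lambda\setminus W|=0$. ∎

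### 7.4. Proof of Theorem B

Absolute continuity was proved in §7.2. Let $\nu^n_t$ now be the measure giving mass $\mathfrak m[a]$ to $\pi_t(a\omega)$ for each $a\in L_n$. Put
$$V_{n,q}(t)=\|\varphi_{2^q\delta_n}*\nu^n_t-\mu_t\|_1.$$
By (7.3) and Proposition 5,
$$\limsup_{n\to\infty}\int_IV_{n,q}\le C_\epsilon2^{-q/2}+2\epsilon.$$
Since $\epsilon$ is arbitrary, the left side tends to $0$ as $q\to\infty$.

Let $0\le v_n\le1$ with $\sum v_n=\infty$. Fatou's lemma shows that, for almost every $t$,
$$\inf_q\ \liminf_{N\to\infty}\frac{\sum_{n\le N}v_nV_{n,q}(t)}{\sum_{n\le N}v_n}=0.$$
For such $t$ and any $\epsilon,\epsilon'>0$, Markov's inequality gives a $q$ such that $\mathcal N=\{n:V_{n,q}(t)\le\epsilon\}$ satisfies
$$\limsup_{N\to\infty}\frac{\sum_{n\le N,\ n\in\mathcal N}v_n}{\sum_{n\le N}v_n}>1-\epsilon'.$$

With $v_n=1$, this verifies the hypothesis of Lemma 8 for all $h\in\mathscr H$ at once. With $v_n=\min(h(n),1)$, it verifies the hypothesis for any one given divergent $h$. The hypothesis is unchanged when $h$ is multiplied by a positive constant, and $\mathfrak m[a]\asymp\delta_n$ on $L_n$. Both parts therefore follow from Lemma 8. ∎
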